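# The kinetic Lamb–Oseen vortex at all times, and the Navier–Stokes limit for measure-valued vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dolce and Gallagher showed that the Boltzmann solution issued from a point vortex, regularized at a large multiple of the mean free path $\varepsilon$, departs from the fluid solution for $t\lesssim\varepsilon^2|\ln\varepsilon|^{-6}$. We prove that this solution is global and that its distance to the fluid solution is comparable to $\varepsilon t/(\varepsilon^2+t)^2$ for all $0\le t\le1$. In particular, it converges to the Lamb–Oseen vortex at every positive time. We describe the transition layer $t\sim\varepsilon^2$ and extend their pointwise bounds to the optimal time scale $\varepsilon^2$. We also prove the global hydrodynamic limit when the initial vorticity is any finite measure, mollified at the same scale, with rate $\varepsilon^{1-\beta}$ for every $\beta>0$. The measure need not be small or symmetric.

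## 1. Results

### 1.1 Setting and previous work

Let $x,v\in\mathbb R^2$ and $\mu=(2\pi)^{-1}e^{-|v|^2/2}$. As in [DG], put
$$Q(F_1,F_2)=\int_{\mathbb R^2\times\mathbb S^1}|v-v_*|\,[F_1(v_*')F_2(v')-F_1(v_*)F_2(v)]\,d\mathsf e\,dv_*,\qquad v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\mathsf e .$$
Let $\Gamma(f,h)$ be the symmetrization of $\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu h)$, and let $L=2\Gamma(\sqrt\mu,\cdot)$. We study
$$\partial_tf^\varepsilon+\varepsilon^{-1}v\cdot\nabla_xf^\varepsilon=\varepsilon^{-2}Lf^\varepsilon+\varepsilon^{-1}\Gamma(f^\varepsilon,f^\varepsilon).\tag{1}$$

We write $(\cdot,\cdot)$ for the product of $L^2_v$, $\mathbf P$ for the orthogonal projection on $\ker L$, and $\mathbf P^\perp=I-\mathbf P$. The moments $\rho[f],u[f],\theta[f]$ are the products of $f$ with $\sqrt\mu$, $v\sqrt\mu$ and $(|v|^2/2-1)\sqrt\mu$. With $\phi=v_1v_2\sqrt\mu$, set
$$\nu=-(L^{-1}\phi,\phi)>0,\qquad c_*=-(L\phi,\phi)>0.$$
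"Navier–Stokes" means the incompressible system with viscosity $\nu$. The Biot–Savart kernel is $\mathcal K=x^\perp/(2\pi|x|^2)$, and the Lamb–Oseen vortex is $u_{\rm LO}(t)=e^{\nu t\Delta}\mathcal K$.

Strong limits from (1) to Navier–Stokes are known for finite-energy Sobolev data [BU, GT, GL, CGT]. These results exclude point vortices. Kim and Nguyen [KN] derive point-vortex dynamics from kinetic data already smoothed by the fluid flow.

For a vortex core of size $\varepsilon$, the best result known to us is [DG, Theorem 1.2]. It concerns the datum $u^\varepsilon_{\rm in}\cdot v\sqrt\mu$, where
$$u^\varepsilon_{\rm in}=\frac1{2\pi}\chi(\varepsilon^\gamma|x|)\frac{x^\perp}{|x|^2+K^2\varepsilon^2}.\tag{2}$$
Here $K$ is large, $0<\gamma<1$, and $\chi$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let
$$f^\varepsilon_{\rm LO}=e^{\nu t\Delta}u^\varepsilon_{\rm in}\cdot v\sqrt\mu,\qquad \|f\|_{\mathcal X^{1,k}}=\sup_v\langle v\rangle^k\big(\|f\|_{H^1_x}+\|\hat f\|_{L^1_\xi}\big).$$
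For $t\le c\varepsilon^2|\ln\varepsilon|^{-6}$, Dolce and Gallagher construct the solution and prove $\|f^\varepsilon-f^\varepsilon_{\rm LO}\|_{\mathcal X^{1,k}}\gtrsim t/\varepsilon^3$. On an annulus $|x|\sim\varepsilon$, they bound from below the tangential velocity error, the radial velocity, the divergence and $|\rho|+|\theta|$. The respective bounds are $t/\varepsilon^3$, $t^2/\varepsilon^5$, $t^2/\varepsilon^6$ and $t^3/\varepsilon^7$. They leave open the transition layer, the regime $t\gg\varepsilon^2$, and the limit for measure-valued vorticity.

### 1.2 Main theorem

Let $0<\ell\le1$ be the core size. We consider two families of initial velocities.

**(V)** $u_0^\ell=\dfrac\alpha{2\pi}\chi(|x|/R)\dfrac{x^\perp}{|x|^2+\ell^2}$, with any $\alpha\ne0$ and $3\ell\le R\le\infty$.

**(M)** $u_0^\ell=\mathcal K*\varphi_\ell*\omega_0$, where $\omega_0$ is any finite signed measure and $\varphi_\ell=\ell^{-2}\varphi(\cdot/\ell)$. We assume $\int\varphi=1$, $|x|\varphi\in L^1$, and $\varphi\in W^{n,1}$ for all $n$.

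Let $u^\ell$ be the Navier–Stokes solution with datum $u_0^\ell$, and let $\bar f=u^\ell\cdot v\sqrt\mu$. In case (V), $u^\ell=e^{\nu t\Delta}u_0^\ell$. In case (M), let $u_{\rm NS}$ be the unique solution with initial vorticity $\omega_0$ [GG].

Fix an integer $N\ge5$ and $k>2$. For a length $\lambda>0$, define the scale-invariant norms
$$|w|_{\lambda,p}=\|\lambda w(\lambda\,\cdot)\|_{W^{N,p}},\qquad\|f\|_\lambda=\sup_v\langle v\rangle^k|f(\cdot,v)|_{\lambda,2}.$$
By scaling and Sobolev embedding, for $j\le3$,
$$\sup_{x,v}\langle v\rangle^k|\nabla_x^jf|\lesssim\lambda^{-1-j}\|f\|_\lambda,\qquad\|f\|_{L^\infty_xL^2_v}\lesssim\|f\|_{\mathcal X^{1,k}}\lesssim(1+\lambda^{-1})\|f\|_\lambda.\tag{3}$$

**Theorem.** In case (V) let $a=\frac12$. In case (M) fix any $a\in(0,\frac12)$. There are constants $K_0,C,c>0$, independent of $\varepsilon,\ell,R$, such that the following holds whenever $K_0\varepsilon\le\ell\le1$. Write
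$$\lambda=\sqrt{\ell^2+t},\qquad m=\min(1,t/\varepsilon^2).$$

**(i) Global existence.** Equation (1) has a global mild solution with datum $u_0^\ell\cdot v\sqrt\mu$, and
$$\|f^\varepsilon(t)-\bar f(t)\|_\lambda\le C\,m\,\frac\varepsilon\ell\Big(\frac\ell\lambda\Big)^{2a}\qquad(t\ge0).$$
It is unique among mild solutions for which $\varepsilon\|f\|_{L^\infty}$ is below a universal constant.

**(ii) Hydrodynamic limit.** In case (V), for $t>0$,
$$\sup_{x,v}\langle v\rangle^k|f^\varepsilon(t)-\alpha u_{\rm LO}(t)\cdot v\sqrt\mu|\le C(\ell/t+1/R).$$
In case (M), for $t\ge\ell^2$,
$$\|f^\varepsilon(t)-u_{\rm NS}(t)\cdot v\sqrt\mu\|_{\sqrt t}\le C(\ell^2/t)^a.$$

**(iii) Transition layer.** Let $H^\ell=\Gamma(\bar f,\bar f)-v\cdot\nabla_x\bar f$, which is orthogonal to $\ker L$. For all $t\ge0$,
$$\big\|\mathbf P^\perp f^\varepsilon(t)-\varepsilon(e^{tL/\varepsilon^2}-I)L^{-1}H^\ell(t)\big\|_{L^\infty_xL^2_v}\le C\,\frac{\varepsilon m}{\lambda^2}\cdot\frac\varepsilon\ell\Big(\frac\ell\lambda\Big)^{2a}.$$

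**(iv) Lower bound.** Assume either case (V) and $\lambda\le cR$, or case (M) with $\omega_0$ having an atom and $\lambda\le c$. Then
$$\|\mathbf P^\perp f^\varepsilon(t)\|_{L^\infty_xL^2_v}\ge c\,\varepsilon m/\lambda^2.$$

**(v) The core.** In case (V), for $t\le c\varepsilon^2$ and $\ell\le|x|\le2\ell$,
$$|u_{\rm tan}[f^\varepsilon-\bar f]|\asymp\frac t{\ell^3},\quad u_{\rm rad}[f^\varepsilon]\asymp\frac{t^2}{\varepsilon^2\ell^3},\quad-\operatorname{div}u[f^\varepsilon]\asymp\frac{t^2}{\varepsilon^2\ell^4},\quad\rho[f^\varepsilon]\asymp\frac{t^3}{\varepsilon^3\ell^4}.$$

Taking $\alpha=1$, $\ell=K\varepsilon$ and $R=\varepsilon^{-\gamma}$, and using (3) and $\mathbf P^\perp\bar f=0$, gives the following.

**Corollary.** Fix $K\ge K_0$. For small $\varepsilon$, the solution with datum (2) is global, and
$$\|f^\varepsilon(t)-f^\varepsilon_{\rm LO}(t)\|_{\mathcal X^{1,k}}\asymp_K\frac{\varepsilon t}{(\varepsilon^2+t)^2}\qquad(0\le t\le1).$$
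For all $t>0$, its uniform distance to $u_{\rm LO}\cdot v\sqrt\mu$ is $O_K(\varepsilon/t+\varepsilon^\gamma)$. All the lower bounds of [DG, Theorem 1.2] hold for $t\le c\varepsilon^2$.

Thus the deviation peaks at size $\varepsilon^{-1}$ when $t\sim\varepsilon^2$, and it is large exactly when $\varepsilon^3\ll t\ll\varepsilon$. By (i) and (3), each lower bound of [DG] fails once $t/\varepsilon^2$ is large, so the time scale $\varepsilon^2$ is optimal.

In case (M) with an atom, (iv) rules out $a>\frac12$. We do not prove the endpoint $a=\frac12$ for general measures. As in [DG], the ratio $\ell/\varepsilon$ must be large, but it may stay fixed as $\varepsilon\to0$.

**Method.** Following [GT], we perturb around the fluid solution. The linearized term is large, and Gronwall's lemma would lose a power of $t/\ell^2$. We split this term into a slow part, an acoustic part and a small remainder. By dispersion, composing with the acoustic part gives a small operator. It remains to invert the slow part. We do this by symmetry in case (V), and by an $L^p$ stability estimate in case (M).

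## 2. Preliminaries

### 2.1 Core units

Set $\eta=\varepsilon/\ell\le1$ and
$$g(t,x,v)=\ell f^\varepsilon(\ell^2t,\ell x,v),\quad u(t,x)=\ell u^\ell(\ell^2t,\ell x),\quad\bar g=u\cdot v\sqrt\mu,\quad\omega=\operatorname{curl}u.$$
Then $g$ solves (1) with $\eta$ in place of $\varepsilon$. We use these units unless stated otherwise, and write
$$\tau=1+t,\qquad\sigma=1+s,\qquad[w]_{t,p}=|w|_{\sqrt\tau,p}.$$
Implicit constants never depend on $\eta,\ell,R$ or time. The initial vorticity $\omega(0)$ is bounded in every $W^{n,1}$, uniformly in $\ell$ and $R$.

### 2.2 Known results that we use

**(F1) Decay estimates** [GGS, Chapter 2]. For $i,j\ge0$,
$$\|\partial_t^i\nabla^j\omega\|_q\lesssim\tau^{\frac1q-1-i-\frac j2}\ \ (1\le q\le\infty),\qquad\|\partial_t^i\nabla^ju\|_q\lesssim\tau^{\frac1q-\frac12-i-\frac j2}\ \ (2<q\le\infty).$$
With $t$ in place of $\tau$, the constants depend only on a bound for $\|\omega(0)\|_1$. For $t\le1$ one uses propagation of regularity. Also $\|\nabla u\|_q\lesssim\|\omega\|_q$ for $1<q<\infty$.

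**(F2) Uniqueness** [GG, Theorems 1.1 and 1.2]. For each finite measure, the vorticity equation has exactly one solution in $C((0,\infty);L^1\cap L^\infty)$ that is bounded in $L^1$ and tends weak-$*$ to that measure as $t\to0$.

**(F3) Linear stability of one vortex** ([GW]; see [GM, Proposition 2.4]). Let $w$ solve Navier–Stokes linearized at $\alpha u_{\rm LO}$ for $t\ge1$, with $w(1)\in C_c^\infty$ divergence free. Then $\operatorname{curl}w=t^{-1}\Omega(t,x/\sqrt t)$, where $\int\Omega=0$ and $\|\langle y\rangle^3\Omega(t)\|_2=O(t^{-1/2})$. This holds for every $\alpha\in\mathbb R$.

**(F4) Spectral decomposition** ([EP]; see [GT, Appendix A] and [GL]). The operator $L$ is self-adjoint, and $L\le-c$ on $(\ker L)^\perp$. For $0<|\xi|\le\xi_0$ there are four mutually annihilating projectors $P_j(\xi)$ commuting with $L-iv\cdot\xi$. On their ranges this operator acts as a scalar $z_j(\xi)$, and
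$$z_j=ic_j|\xi|-\nu_j|\xi|^2+O(|\xi|^3),\qquad\operatorname{Re}z_j\le-c|\xi|^2,\qquad P_j=P_j^0+O(|\xi|).$$
Here $\nu_j>0$, $\nu_1=\nu$, $c_1=c_2=0$ and $c_{3,4}=\pm\sqrt2$. The $P_j^0$ are the orthogonal projectors onto
$$\frac{\xi^\perp}{|\xi|}\cdot v\sqrt\mu,\qquad\psi:=\Big(\frac{|v|^2}2-2\Big)\sqrt\mu,\qquad\Big(\frac{|v|^2}2\mp\sqrt2\,\frac\xi{|\xi|}\cdot v\Big)\sqrt\mu.$$
Setting $P_j=0$ for $|\xi|>\xi_0$, we have $\|e^{t(L-iv\cdot\xi)}(I-\sum_jP_j)\|_{L^2_v\to L^2_v}\lesssim e^{-ct}$, uniformly in $\xi$.

### 2.3 The collision operator

Let $L^\infty_k$ have norm $\sup_v\langle v\rangle^k|f|$. Suppose that $Y_1,Y_2,Y$ are Banach spaces of functions of $x$ with a continuous product $Y_1\times Y_2\to Y$. Since $\langle v\rangle\le\langle v'\rangle\langle v_*'\rangle$, Minkowski's inequality gives, for $k\ge0$,
$$\|\Gamma(f,h)\|_{L^\infty_{k-1}Y}\lesssim\|f\|_{L^\infty_kY_1}\|h\|_{L^\infty_kY_2}.\tag{4}$$

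Write $L=-\varkappa(v)+G$, where $\varkappa\asymp\langle v\rangle$ is the collision frequency. Parametrize collisions by $v'=v+yn$, $v_*'=v+y'n^\perp$, $v_*=v+yn+y'n^\perp$, and integrate in $y'$. This gives $|Gf|\le G^+|f|$, where
$$G^+f=C\langle v\rangle\int_{\mathbb S^1}\int_{\mathbb R}e^{-cy^2-c(v\cdot n)^2}f(v+yn)\,dy\,dn+C\mu^{1/4}\int\mu^{1/4}f .$$
Since $\int e^{-c(v\cdot n)^2}dn\lesssim\langle v\rangle^{-1}$, the operator $G^+$ is bounded on $L^\infty_k$ for all $k\ge0$. By symmetry, $G$ is bounded on $L^2_v$. Hence $\|\langle v\rangle L^{-1}h\|_2\lesssim\|h\|_2$ when $\mathbf Ph=0$.

For every $\beta>0$ we also have
$$\|G^+f\|_{L^\infty_{k-1}}\le\beta\|f\|_{L^\infty_k}+C_\beta\|f\|_{L^2_v}.\tag{5}$$
Indeed, the regions where $|v|$ is large or $|y|$ is small give the first term. On the rest, use Cauchy–Schwarz in polar coordinates centred at $v$.

Mild solutions are defined by Duhamel's formula for $\partial_t+\eta^{-1}v\cdot\nabla_x+\eta^{-2}\varkappa$. Suppose that two solutions with the same datum satisfy $\eta\|g_i\|_\infty\le c_0$. By (4) with $k=0$, their difference $d$ satisfies
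$$\|d\|_{L^\infty([0,T]\times\mathbb R^4)}\le C(T\eta^{-2}+c_0)\|d\|_{L^\infty([0,T]\times\mathbb R^4)}.$$
Taking $c_0$ and $T$ small and iterating proves the uniqueness in (i).

We have $\mathbf P\Gamma=0$. Differentiating $Q(\mathcal M,\mathcal M)=0$ twice along Maxwellians $\mathcal M$ gives
$$\Gamma(f,h)=-\tfrac12L(fh/\sqrt\mu)\qquad(f,h\in\ker L).\tag{6}$$
Put $A=v\otimes v-\frac12|v|^2I$ and $B=u\otimes u-\frac12|u|^2I$. Then $\operatorname{div}B=\omega u^\perp$, and
$$H:=\Gamma(\bar g,\bar g)-v\cdot\nabla\bar g=-\tfrac12B:L(A\sqrt\mu)-\nabla u:A\sqrt\mu .$$
In particular $\mathbf PH=0$. By isotropy,
$$(H,A\sqrt\mu)=-\Sigma,\qquad\Sigma:=\nabla u+\nabla u^T-c_*B.\tag{7}$$

### 2.4 Function spaces

Define
$$\|r\|_E=\sup_{t,v}\tau^a\langle v\rangle^k[r(t)]_{t,2},\qquad\|h\|_F=\sup_{t,v}\tau^{a+\frac12}\langle v\rangle^{k-1}\big([h(t)]_{t,2}+[h(t)]_{t,3/2}\big).$$
We use three variants of the norm of $E$:

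- $E_3$ has $[\cdot]_{t,3}$ in place of $[\cdot]_{t,2}$;
- $E'$ has $k-1$ in place of $k$;
- $E_0$ has norm $\sup_t\tau^a\|\langle\sqrt\tau\xi\rangle^N\hat r(t)\|_{L^2_{\xi,v}}$.

By (F1), $[u]_{t,q}\lesssim1$ for $q\in\{3,6,\infty\}$. A product costs a factor $\tau^{-1/2}$ in the scaled norms, and $H^N\cdot H^N\subset H^N\cap W^{N,1}$. Thus (4) and Hölder's inequality give
$$\|\Gamma(r,r')\|_F\lesssim\|r\|_E\|r'\|_E,\qquad\|\Gamma(\bar g,r)\|_F\lesssim\min(\|r\|_E,\|r\|_{E_3}).\tag{8}$$

For $s\le t$,
$$\langle\sqrt\tau\xi\rangle\le\langle\sqrt\sigma\xi\rangle\langle\sqrt{t-s}\,\xi\rangle,\qquad\tau/\sigma\le1+t-s.\tag{9}$$
So either factor $e^{-c(t-s)|\xi|^2}$ or $e^{-c(t-s)/\eta^2}$ lets us replace $\langle\sqrt\tau\xi\rangle$ by $\langle\sqrt\sigma\xi\rangle$, at the price of decreasing $c$. The second factor also absorbs powers of $\tau/\sigma$.

## 3. Linear kinetic estimates

Let $U(t)$ be the semigroup generated by $\eta^{-2}L-\eta^{-1}v\cdot\nabla_x$, and put
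$$\Psi h(t)=\eta^{-1}\int_0^tU(t-s)h(s)\,ds.$$
The equation for $r=g-\bar g$ is
$$r=r_*+2\Psi\Gamma(\bar g,r)+\Psi\Gamma(r,r),\qquad r_*:=\Psi(H-\eta\partial_t\bar g).\tag{10}$$

The first lemma is a form of the classical Grad–Ukai argument.

**Lemma 1.** $\|\Psi h\|_E\lesssim\|\Psi h\|_{E_0}+\eta\|h\|_{E'}$.

*Proof.* The function $r=\Psi h$ satisfies
$$r(t,x,v)=\int_0^te^{-\varkappa(v)(t-s)/\eta^2}\,(\eta^{-2}Gr+\eta^{-1}h)\big(s,x-\tfrac{t-s}\eta v,v\big)\,ds.$$
Since $G^+$ is bounded, Picard iteration shows that $r$ is locally bounded in time with values in $L^\infty_kH^N$. Let $q(t,v)=\tau^a[r(t,\cdot,v)]_{t,2}$. Translation invariance and (9) give
$$\|q(t)\|_{L^\infty_k}\lesssim\sup_{s\le t}\|G^+q(s)\|_{L^\infty_{k-1}}+\eta\|h\|_{E'}.$$
Apply (5) with $\beta$ small, and absorb the resulting term on each finite time interval. ∎

Set $\zeta_j=ic_j|\xi|/\eta-\nu_j|\xi|^2$.

**Lemma 2.** The following bounds hold in $L^2_v$. If $\mathbf Ph=0$, then
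$$\Big\|\eta^{-1}\hat U(t,\xi)h-\sum_je^{t\zeta_j}P_j^0(iv\cdot\xi)L^{-1}h\Big\|\lesssim\Big(|\xi|\min(1,\eta|\xi|)e^{-ct|\xi|^2}+\eta^{-1}e^{-ct/\eta^2}\Big)\|h\|.\tag{11}$$
If $h\in\ker L$, then
$$\Big\|\hat U(t,\xi)h-\sum_je^{t\zeta_j}P_j^0h\Big\|\lesssim\eta|\xi|\big(e^{-ct|\xi|^2}+e^{-ct/\eta^2}\big)\|h\|.\tag{12}$$

*Proof.* For $\eta|\xi|>\xi_0$, estimate each term separately using (F4). For $\eta|\xi|\le\xi_0$, we have
$$|e^{tz_j(\eta\xi)/\eta^2}-e^{t\zeta_j}|\lesssim\eta|\xi|e^{-ct|\xi|^2}.$$
If $\mathbf Ph=0$, the eigenvalue relation and $P_j^0L^{-1}h=0$ give
$$P_j(\eta\xi)h=P_j(\eta\xi)\big(i\eta v\cdot\xi+z_j(\eta\xi)\big)L^{-1}h=\eta P_j^0(iv\cdot\xi)L^{-1}h+O(\eta^2|\xi|^2\|h\|).$$
If $h\in\ker L$, then $(I-\sum_jP_j(\eta\xi))h=O(\eta|\xi|\|h\|)$. Both bounds now follow from (F4). ∎

For $\mathbf Ph=0$, define
$$\widehat{\Psi_jh}(t)=\int_0^te^{(t-s)\zeta_j}P_j^0(iv\cdot\xi)L^{-1}\hat h(s)\,ds.$$
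The slow, acoustic and remainder parts of $\Psi$ are
$$\Psi_{\rm sl}=\Psi_1+\Psi_2,\qquad\Psi_{\rm ac}=\Psi_3+\Psi_4,\qquad\Psi_{\rm re}=\Psi-\Psi_{\rm sl}-\Psi_{\rm ac}.$$

**Lemma 3.** If $\mathbf Ph=0$, then
$$\|\Psi_jh\|_E\lesssim\|h\|_F,\qquad\|\Psi_{\rm ac}h\|_{E_3}+\|\Psi_{\rm re}h\|_E\lesssim\eta^{1/6}\|h\|_F.$$

*Proof.* Let $\|h\|_F=1$. Since $L^\infty_{k-1}\subset L^2_v$,
$$\sum_{n\le N}\sigma^{n/2}\|\nabla^nh(s)\|_{L^2_vL^{3/2}_x}\lesssim\sigma^{-1/3-a}.\tag{13}$$
For $b\in\{1,\frac76\}$, put
$$I_b(t,\xi)=\int_0^t|\xi|^be^{-c(t-s)|\xi|^2}\|\hat h(s,\xi)\|_{L^2_v}\,ds.$$
Use (9), place the multiplier in $L^6_\xi$, and apply Hausdorff–Young to (13). As $\frac13+a<1$, we obtain
$$\|\langle\sqrt\tau\xi\rangle^NI_b\|_{L^2_\xi}\lesssim\int_0^t(t-s)^{-\frac b2-\frac16}\sigma^{-\frac13-a}ds\lesssim\tau^{-a}.\tag{14}$$
The functions $\Psi_jh$ take values in $\ker L$, where all our velocity norms are equivalent. So the case $b=1$ proves the first bound.

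*Acoustic part.* By stationary phase, a smooth symbol supported in an annulus and multiplied by $e^{iy|\xi|}$ has inverse Fourier transform $O(|y|^{-1/2})$ in $L^\infty$. Let $q(\xi)$ be homogeneous of degree $n\ge1$ and smooth away from $0$. A dyadic sum and scaling give, for $j=3,4$,
$$\|q(D)e^{t\zeta_j(D)}\|_{L^1\to L^\infty}\lesssim t^{-\frac n2-1}(\eta/\sqrt t)^{1/2}.$$
Interpolating with the $L^2$ bound gives
$$\|q(D)e^{t\zeta_j(D)}\|_{L^{3/2}\to L^3}\lesssim t^{-\frac n2-\frac13}(\eta/\sqrt t)^{1/6}.$$
The components of $\Psi_{\rm ac}h$ are time integrals of such operators, with $n=1$, applied to products of $h$ with fixed elements of $L^2_v$. To treat $n'\le N$ further derivatives, use $\tau^{n'/2}\lesssim\sigma^{n'/2}+(t-s)^{n'/2}$. Place the derivatives on $h$ for the first term and on the kernel for the second. By (13),
$$\langle v\rangle^k[\Psi_{\rm ac}h]_{t,3}\lesssim\eta^{1/6}\tau^{1/6}\int_0^t(t-s)^{-\frac{11}{12}}\sigma^{-\frac13-a}ds\lesssim\eta^{1/6}\tau^{-a}.$$

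*Remainder.* Since $\min(1,\eta|\xi|)\le(\eta|\xi|)^{1/6}$, estimates (11) and (14) give $\|\Psi_{\rm re}h\|_{E_0}\lesssim\eta^{1/6}$. The last term of (11) contributes $O(\eta)$.

To recover the velocity weight, let $z=\sum_j\Psi_jh$ and $z^\flat=\mathbf 1_{\eta|D|\le1}z$. Put $h^\flat=\eta\partial_tz^\flat+v\cdot\nabla z^\flat$. Since $Lz^\flat=0$ and $z^\flat(0)=0$, we have $z^\flat=\Psi h^\flat$. On $\{\eta|\xi|\le1\}$ we have $\eta^2|\zeta_j|\lesssim\eta|\xi|$. Therefore
$$|\hat z-\hat z^\flat|+\eta|\hat h^\flat|\lesssim\mu^{1/4}(v)\big(\eta^{1/6}I_{7/6}+\eta\|\hat h(t,\xi)\|_{L^2_v}\big).$$
It follows that $\|z-z^\flat\|_E+\eta\|h^\flat\|_{E'}\lesssim\eta^{1/6}$. Now apply Lemma 1 to $\Psi(h-h^\flat)=\Psi_{\rm re}h+z-z^\flat$. ∎

The next estimate gives the sharp rate. Although $u\otimes u$ need not be integrable, its traceless part has a bounded Fourier transform.

**Lemma 4.** $\|r_*\|_E\lesssim\eta$.

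*Proof.* We first show that, for $i=0,1$ and every $n$,
$$|\partial_t^i\hat B(t,\xi)|\lesssim\tau^{-i}\langle\sqrt\tau\xi\rangle^{-n}.\tag{15}$$
Because $B$ is symmetric and traceless, $|\xi||\partial_t^i\hat B|\asymp|\partial_t^i\widehat{\omega u}|$. The symmetrization of Delort and Schochet [D, S] gives
$$\widehat{\omega u}(\xi)=\frac12\iint(e^{-ix\cdot\xi}-e^{-iy\cdot\xi})\,\mathcal K(x-y)\,\omega(x)\omega(y)\,dx\,dy.$$
The kernel is $O(|\xi|)$, so (F1) proves (15) for $n=0$. The other cases follow from $\|\partial_t^i\nabla^j(\omega u)\|_1\lesssim\tau^{-i-(j+1)/2}$.

In case (V), rotational symmetry gives $\int\partial_tB\,dx=0$ and $|x||u|\le\|\omega\|_1/2\pi$. Also $\|\partial_tu\|_1=\nu\|\nabla\omega\|_1\lesssim\tau^{-1/2}$. Hence $\||x|\partial_tB\|_1\lesssim\tau^{-1/2}$. Together with (15), this yields
$$|\partial_t\hat B|\lesssim\tau^{-1/2}|\xi|\langle\sqrt\tau\xi\rangle^{-n}\qquad\text{in case (V)}.\tag{16}$$

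By (6) and the Navier–Stokes equations, $\Psi_{\rm sl}\Gamma(\bar g,\bar g)=\bar g-e^{\nu t\Delta}\bar g(0)$; see the computation (17) below. Duhamel's formula, applied at each $\xi\ne0$, then gives
$$r_*=(U(t)-e^{\nu t\Delta})\bar g(0)+\Psi_{\rm re}\Gamma(\bar g,\bar g)+\Psi_{\rm ac}\Gamma(\bar g,\bar g).$$
The Fourier transforms of the first two terms are $O(\eta\langle\sqrt\tau\xi\rangle^{-n})$ in $L^2_v$, for every $n$. For the first, use (12) and $|\xi||\hat u(0)|\lesssim\langle\xi\rangle^{-n}$. For the second, use (11), (15) and (9).

For the third term, integrate by parts in time. Since $|\zeta_j|\ge|\xi|/\eta$ for $j=3,4$,
$$|\xi|\Big|\int_0^te^{(t-s)\zeta_j}\hat B\,ds\Big|\le\eta\Big(|\hat B(t)|+e^{-ct|\xi|^2}|\hat B(0)|+\int_0^te^{-c(t-s)|\xi|^2}|\partial_s\hat B|\,ds\Big).$$
By (15), this is $O(\eta\log(2+t)\langle\sqrt\tau\xi\rangle^{-n})$. In case (V), (16) removes the logarithm, because $\int_0^t\sigma^{-1/2}|\xi|\,ds\le2\sqrt\tau|\xi|$.

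Now $\|\langle\sqrt\tau\xi\rangle^{-2}\|_{L^2_\xi}\asymp\tau^{-1/2}$, and $a<\frac12$ in case (M). So $\|r_*\|_{E_0}\lesssim\eta$ in both cases. Finally, (F1) and the equation for $u$ give $\|H-\eta\partial_t\bar g\|_{E'}\lesssim1$. Lemma 1 concludes the proof. ∎

## 4. The slow part

Let $Z\subset E$ be the closed subspace of functions $z=w\cdot v\sqrt\mu+\vartheta\psi$ with $\operatorname{div}w=0$. We identify $z$ with $(w,\vartheta)$. The operator $\Psi_{\rm sl}$ takes values in $Z$. By (6),
$$2L^{-1}\Gamma(\bar g,z)=-(u\otimes w):A\sqrt\mu-\vartheta\,u\cdot v\psi.$$
The relevant Gaussian moments are
$$\int A_{ij}A_{pq}\,\mu\,dv=\delta_{ip}\delta_{jq}+\delta_{iq}\delta_{jp}-\delta_{ij}\delta_{pq},\qquad(v_i\psi,v_j\psi)=\delta_{ij}(\psi,\psi).$$
With $\mathbb P$ the Leray projector, they give
$$\mathcal Tz:=2\Psi_{\rm sl}\Gamma(\bar g,z)=-\int_0^t\Big(e^{\nu(t-s)\Delta}\mathbb P\operatorname{div}(u\otimes w+w\otimes u),\ e^{\nu_2(t-s)\Delta}\operatorname{div}(u\vartheta)\Big)ds.\tag{17}$$

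In case (V), we restrict all spaces from now on to functions invariant under simultaneous rotations of $x$ and $v$. All our operators preserve this symmetry, and $r_*$ has it.

**Proposition 5.** The operator $I-\mathcal T$ is invertible on $Z$, and its inverse is bounded uniformly in $\ell$ and $R$.

*Proof in case (V).* By symmetry and $\operatorname{div}w=0$, the field $w$ is azimuthal and $\vartheta$ is radial. Then $\operatorname{div}(u\otimes w+w\otimes u)$ is a radial gradient, and $u\cdot\nabla\vartheta=0$. Hence $\mathcal T=0$. ∎

The rest of this section treats case (M). **Lemmas 6 and 7 are in the original variables.**

### 4.1 Small and large times

We first note a consequence of (F1) and (F2).

> **Weak continuity.** If a sequence of initial vorticities is bounded in $L^1$ and converges weak-$*$ to a measure, then the velocities converge, at each $t>0$ and $x$, to the velocity of the solution issued from that measure.

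Indeed, (F1) with $t$ in place of $\tau$ gives a subsequence of vorticities converging locally smoothly for $t>0$. The limit obeys the same bounds, so it lies in $C((0,\infty);L^1\cap L^\infty)$. The Biot–Savart law passes to the limit, because distances greater than $\varrho$ contribute $O(1/\varrho)$. For any test function $\Xi$,
$$\Big|\int(\omega(t)-\omega(0))\,\Xi\Big|\lesssim t\|\Delta\Xi\|_\infty+\sqrt t\,\|\nabla\Xi\|_\infty.\tag{18}$$
This identifies the initial trace of the limit, and (F2) then identifies the limit.

Let $\sum_i\alpha_i\delta_{x_i}$ be the atomic part of $\omega_0$, and let $M$ be the total variation of $\omega_0$. The next lemma uses the rescaling method of [GGS] and the decomposition into Oseen vortices of [GG].

**Lemma 6.** As $t\to0$ and $\ell^2/t\to0$,
$$\sqrt t\,\Big\|u^\ell(t)-\sum_i\alpha_iu_{\rm LO}(t,\cdot-x_i)\Big\|_\infty\to0.$$
As $t\to\infty$, uniformly in $\ell\le1$,
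$$\sqrt t\,\|u^\ell(t)-\omega_0(\mathbb R^2)u_{\rm LO}(t)\|_\infty\to0.$$

*Proof.* Take sequences $t_n,\ell_n$ as in the first claim, and arbitrary points $y_n$. Rescale space by $x\mapsto(x-y_n)/\sqrt{t_n}$ and time by $t\mapsto t/t_n$. Along a subsequence, each rescaled atom converges in $\mathbb R^2\cup\{\infty\}$, and at most one has a finite limit. The non-atomic part has uniformly small variation on small balls, and the rescaled mollification length tends to zero.

So the rescaled initial vorticities converge weak-$*$ to a single $\alpha_i\delta_y$ or to $0$. By weak continuity, $\sqrt{t_n}\,u^{\ell_n}(t_n,y_n)$ tends to $\alpha_iu_{\rm LO}(1,-y)$ or to $0$. The rescaled sum of vortices has the same limit, by dominated convergence. This proves the first claim.

The second is proved in the same way. The rescaled data now converge to $\omega_0(\mathbb R^2)\delta_y$ or to $0$. ∎

### 4.2 Stability in $L^p$

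Fix $1<p<2$. Let $S_b(t,s)$ be the propagator, on divergence-free fields in $L^p$, of
$$\partial_tw-\nu\Delta w+\mathbb P\operatorname{div}(b\otimes w+w\otimes b)=0.$$
Since $\|\mathcal K(\cdot-y)-\mathcal K\|_p=C_p|y|^{2/p-1}$, we have
$$\|\mathcal K*\Omega\|_p\lesssim\int|y|^{2/p-1}|\Omega(y)|\,dy\qquad\text{if }\int\Omega=0.\tag{19}$$

**Lemma 7.** Let $b=u^\ell$ or $b=\frac12(u^\ell+u^{\ell/2})$. For every $\beta>0$, uniformly in $\ell\le1$ and $0\le s\le t$,
$$\|S_b(t,s)\|_{L^p\to L^p}\le C_\beta\Big(\frac{\ell^2+t}{\ell^2+s}\Big)^{2\beta}.$$

*Proof.* The operator $e^{\nu t\Delta}\mathbb P\operatorname{div}$ has a convolution kernel $\mathcal O(t)$ with $\|\mathcal O(t)\|_1=Ct^{-1/2}$. For any bounded field $b$ on a fixed interval $[1,\Lambda]$,
$$S_b(\cdot,1)=\sum_{n\ge0}V_b^nS_0(\cdot,1),\qquad V_bw(t)=-\int_1^t\mathcal O(t-s)*(b\otimes w+w\otimes b)\,ds.\tag{20}$$
On $C([1,\Lambda];L^p)$ we have $\|V_{b_1}\cdots V_{b_n}\|\le C_\Lambda^n(n!)^{-1/2}\prod_i\|b_i\|_\infty$. So $S_b(\Lambda,1)$ is bounded and Lipschitz in $b$ on bounded subsets of $L^\infty$.

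If $b$ is an Oseen vortex, we can approximate $V_b$ in operator norm by truncating $b$ in space and replacing $\mathcal O$ by a $C_c^\infty$ kernel close to it in $L^1_{t,x}$. We use this approximation twice.

*Step 1: one vortex.* Let $Jw=2^{2/p}w(2\,\cdot)$, which is an isometry of $L^p$, and let $T_\alpha=JS_{\alpha u_{\rm LO}}(4,1)$. By self-similarity, $T_\alpha^n=J^nS_{\alpha u_{\rm LO}}(4^n,1)$. We have $\|T_0\|\le1$. The approximation above and the Arzelà–Ascoli theorem show that $T_\alpha-T_0$ is compact.

Suppose that $T_\alpha$ has a spectral value $\zeta$ with $|\zeta|>1$. By the Fredholm alternative, there is a nonzero functional $w^*$ with $w^*(T_\alpha^nw)=\zeta^nw^*(w)$ for all $w$. For divergence-free $w\in C_c^\infty$, (F3) and (19) give
$$\|T_\alpha^nw\|_p=O(4^{n(1/p-1)}).$$
So $w^*$ vanishes on a dense set, a contradiction. The spectral radius of $T_\alpha$ is therefore at most $1$.

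For each $\alpha$ there is thus an $n$ with $\|T_\alpha^n\|<4^{\beta n}$, and this persists for nearby $\alpha$. By compactness, $\|T_\alpha^n\|\le C_\beta4^{\beta n}$ for all $n$ and $|\alpha|\le M$. Now use $T_\alpha^n-T_0^n=\sum_{j<n}T_\alpha^j(T_\alpha-T_0)T_0^{n-1-j}$ and $\|T_\alpha-T_0\|\lesssim|\alpha|$. For $\Lambda=4^n$ we obtain
$$\|S_{\alpha u_{\rm LO}}(\Lambda,1)-S_0(\Lambda,1)\|\le C_\beta|\alpha|\Lambda^\beta.\tag{21}$$

*Step 2: distant vortices.* Let $b=\sum_ib_i$ be a finite sum of translated Oseen vortices with $\sum_i|\alpha_i|\le M$. Fix $\Lambda$, and let the mutual distances of the centres tend to infinity. For $i\ne j$ we have $\|V_{b_i}V_{b_j}\|\to0$, because the product of the truncated operators eventually vanishes. Hence, by (20),
$$S_b(\Lambda,1)-S_0(\Lambda,1)=\sum_i\big(S_{b_i}(\Lambda,1)-S_0(\Lambda,1)\big)+o(1).$$
By (21), $\limsup\|S_b(\Lambda,1)\|\le1+C_\beta M\Lambda^\beta$. This bound does not depend on the number of vortices.

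*Step 3: conclusion.* Fix $\Lambda=4^n$ so large that $2+C_\beta M\Lambda^\beta\le\Lambda^{2\beta}$. Let $b$ be as in the statement, and rescale $[t,\Lambda t]$ to $[1,\Lambda]$.

As $t\to0$ and $\ell^2/t\to0$, Lemma 6 shows that the rescaled field approaches a sum of Oseen vortices in $L^\infty$. Since $\sum|\alpha_i|<\infty$, finitely many of them suffice, up to an arbitrarily small error in $L^\infty$. Their mutual distances tend to infinity. As $t\to\infty$, the rescaled field approaches a single vortex.

By Steps 1 and 2 and continuity in $b$, there is $T\ge1$, independent of $\ell$, such that
$$\|S_b(\Lambda t,t)\|\le\Lambda^{2\beta}\qquad\text{if }T\ell^2\le t\le1/T\text{ or }t\ge T.$$
On the other hand, $\|b(t)\|_\infty\lesssim(\ell^2+t)^{-1/2}$. So the propagator is uniformly bounded on any interval where $\ell^2+t$ changes by a bounded factor. This covers $[0,T\ell^2]$, $[1/T,T]$, and any part of a block $[t,\Lambda t]$. Composing these bounds proves the lemma. ∎

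*Proof of Proposition 5 in case (M).* We return to core units. Choose $p\in(1,2)$ and $\beta>0$ with
$$a+2\beta<\tfrac1p-\tfrac12.\tag{22}$$
Let $z_0=(w_0,\vartheta_0)\in Z$ have norm $1$. The Volterra equation $(I-\mathcal T)(z_0+z)=z_0$ has a unique solution $z=(w,\vartheta)\in L^\infty_{\rm loc}H^N$. It satisfies $z(0)=0$ and
$$\partial_tw-\nu\Delta w+\mathbb P\operatorname{div}(u\otimes w+w\otimes u)=\mathbb P\operatorname{div}\Phi_1,\qquad\partial_t\vartheta-\nu_2\Delta\vartheta+u\cdot\nabla\vartheta=\operatorname{div}\Phi_2,$$
where $\Phi=-(u\otimes w_0+w_0\otimes u,\,u\vartheta_0)$. Using (F1) with $\frac1q=\frac1p-\frac12$ and with $q=\infty$,
$$\|\Phi(t)\|_p\lesssim\tau^{\frac1p-1-a},\qquad[\Phi(t)]_{t,2}\lesssim\tau^{-\frac12-a}.$$

Consider an interval $[s,t]$ with $\tau\le2\sigma$. After parabolic rescaling by $\sqrt\sigma$, it has length at most $1$, and $u$ is bounded with all its derivatives. Heat kernel bounds and the singular Gronwall lemma give
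$$\|z(t)\|_p\lesssim\|z(s)\|_p+\tau^{1/2}\sup_{[s,t]}\|\Phi\|_p.\tag{23}$$
If $\tau=2\sigma$ or $z(s)=0$, they also give the smoothing estimate
$$[z(t)]_{t,2}\lesssim\tau^{\frac12-\frac1p}\|z(s)\|_p+\tau^{1/2}\sup_{s\le s'\le t}[\Phi(s')]_{s',2}.\tag{24}$$

Split $\Phi$ according to the time intervals $2^j\le\sigma<2^{j+1}$. Estimate the response to each piece by (23) on its own interval. After that interval, use Lemma 7 for $w$ and the $L^p$ contraction property for $\vartheta$. By (22),
$$\|z(t)\|_p\lesssim\sum_{1\le2^j\le\tau}(\tau2^{-j})^{2\beta}\,2^{j(\frac1p-\frac12-a)}\lesssim\tau^{\frac1p-\frac12-a}.$$
Now (24) gives $[z(t)]_{t,2}\lesssim\tau^{-a}$, as required. ∎

## 5. Proof of (i) and (ii)

**Proof of (i).** Split $2\Psi\Gamma(\bar g,\cdot)=\mathcal S+\mathcal W+\mathcal R$ into its slow, acoustic and remainder parts. By (8) and Lemma 3:

- $\mathcal S$ and $\mathcal W$ are bounded from $E$ to $E$ and from $E_3$ to $E$;
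- $\mathcal W:E\to E_3$ and $\mathcal R:E\to E$ have norm $O(\eta^{1/6})$.

Therefore, as operators on $E$,
$$\|\mathcal W^2\|+\|\mathcal S\mathcal W\|+\|\mathcal R\|\lesssim\eta^{1/6}.$$
The operator $\mathcal S$ maps $E$ into $Z$ and equals $\mathcal T$ on $Z$. By Proposition 5, for small $\eta$ the inverses
$$(I-\mathcal S)^{-1}=I+(I-\mathcal T)^{-1}\mathcal S,\qquad(I-\mathcal W)^{-1}=(I+\mathcal W)(I-\mathcal W^2)^{-1}$$
exist and are uniformly bounded. Since
$$I-\mathcal S-\mathcal W-\mathcal R=(I-\mathcal S)(I-\mathcal W)-\mathcal S\mathcal W-\mathcal R,$$
the left side also has a uniformly bounded inverse $\mathcal G$ for small $\eta$.

Equation (10) becomes $r=\mathcal G(r_*+\Psi\Gamma(r,r))$. By (8) and Lemmas 3 and 4, the right side is a contraction on a ball of radius $C\eta$ in $E$, provided $\eta\le1/K_0$. This gives a global solution with
$$\|r\|_E\lesssim\eta.\tag{25}$$

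We run this construction with $(N+1,k+1)$ in place of $(N,k)$. The remainder satisfies $r(0)=0$ and
$$\partial_tr=\eta^{-2}Lr+\eta^{-1}H+\mathcal E,\qquad\mathcal E=-\partial_t\bar g+\eta^{-1}\big(2\Gamma(\bar g,r)+\Gamma(r,r)-v\cdot\nabla r\big).\tag{26}$$
By (4) and (25),
$$\|\partial_tr\|_{L^\infty_kH^N}\lesssim\eta^{-1}\qquad(t\le1).\tag{27}$$
Combining (25) and (27) gives $\|r(t)\|_{\sqrt\tau}\lesssim\eta\min(1,t/\eta^2)\tau^{-a}$. This is (i) in core units. By (3) and (F1), $\eta\|g\|_\infty\lesssim\eta$, so the solution lies in the uniqueness class. ∎

**Proof of (ii).** In case (V), the difference $u_0^\ell-\alpha\mathcal K$ is the sum of two fields. The regularization contributes one of size $O(\ell)$ in $L^1$, and the cut-off one of size $O(1/R)$ in $L^\infty$. The heat kernel bounds give
$$\|u^\ell(t)-\alpha u_{\rm LO}(t)\|_\infty\lesssim\ell/t+1/R.$$
By (i) and (3), $f^\varepsilon-\bar f$ contributes $O(\varepsilon/t)$.

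In case (M), the difference $w=u^\ell-u^{\ell/2}$ solves exactly the linearized equation with $b=\frac12(u^\ell+u^{\ell/2})$. In core units, (19) gives
$$\|w(0)\|_p\le M\|\mathcal K*(\varphi-\varphi_{1/2})\|_p\lesssim1.$$
Lemma 7 gives $\|w(t)\|_p\lesssim\tau^{2\beta}$. Estimate (24), which also holds for this $b$, and (22) then give $[w]_{t,2}\lesssim\tau^{-a}$ for $t\ge1$. In the original variables,
$$|u^\ell(t)-u^{\ell/2}(t)|_{\sqrt t,2}\lesssim(\ell^2/t)^a\qquad(t\ge\ell^2).$$
Apply this with $2^{-j}\ell$ in place of $\ell$, and sum over $j\ge0$. By weak continuity the sum is $u^\ell-u_{\rm NS}$. Adding (i) finishes the proof. ∎

**Remark (positive data).** As in [DG], the initial density $\mu(1+\varepsilon u_0^\ell\cdot v)$ changes sign for large $v$. One may use the local Maxwellian $\mu(v-\varepsilon u_0^\ell)$ instead. By Taylor's formula, $r(0)$ is then $O(\eta)$ in $L^\infty_k(H^N\cap W^{N,p})$ for every $p>1$. The bound $\|\hat U(t,\xi)\|\lesssim e^{-ct|\xi|^2}+e^{-ct}$ and the proof of Lemma 1 give $\|U(\cdot)r(0)\|_E\lesssim\eta$ for every $a<\frac12$. Adding this term to $r_*$ proves (i) for every $a<\frac12$, without the factor $m$. Statement (ii) in case (M) is unchanged.

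## 6. Proof of (iii), (iv) and (v)

In core units, $m=\min(1,t/\eta^2)$.

**Proof of (iii).** By (25), (3), (4) and (F1),
$$\|\mathcal E(t)\|_{L^\infty_xL^2_v}\lesssim\tau^{-1-a},\qquad\|\partial_tH(t)\|_{L^\infty_xL^2_v}\lesssim\tau^{-2}.$$
Since $\mathbf P^\perp g=\mathbf P^\perp r$, equation (26) gives
$$\mathbf P^\perp g(t)=\int_0^te^{(t-s)L/\eta^2}\big(\eta^{-1}H(s)+\mathbf P^\perp\mathcal E(s)\big)\,ds.$$
By the spectral gap and (9), the term containing $\mathcal E$ is $O(\eta^2m\tau^{-1-a})$. Replacing $H(s)$ by $H(t)$ costs $O(\eta^3m\tau^{-2})$. Hence, in $L^\infty_xL^2_v$,
$$\mathbf P^\perp g(t)=\eta(e^{tL/\eta^2}-I)L^{-1}H(t)+O(\eta^2m\tau^{-1-a}).\tag{28}$$
This is (iii) after rescaling. ∎

**Proof of (iv).** We first bound the enstrophy from below, in the original variables. In case (M), let $\alpha\delta_{x_0}$ be an atom of $\omega_0$. In case (V), let $x_0=0$. Put $\Xi(x)=\chi(|x-x_0|/(b\lambda))$, where $b$ is a large constant. By (18),
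$$\int\Xi\operatorname{curl}u^\ell(t)=\int\Xi\operatorname{curl}u_0^\ell+O(1/b).$$
In case (M), the integral on the right equals $\int\Xi\,d\omega_0+O(1/b)$, because $|x|\varphi\in L^1$. Moreover $\int\Xi\,d\omega_0\to\alpha$ as $b\lambda\to0$. In case (V) with $2b\lambda\le R$, the initial vorticity equals $\alpha\ell^2/(\pi(\ell^2+|x|^2)^2)$ on the support of $\Xi$, so the integral is $\alpha+O(1/b)$.

Choose $b$ large and then $c$ small. The left side then has modulus at least $|\alpha|/2$. Cauchy–Schwarz gives, in core units,
$$\|\omega(t)\|_2\gtrsim\tau^{-1/2}.\tag{29}$$

Next, $\int B:\nabla u=-\int\omega u^\perp\cdot u=0$. The integration by parts is justified by $u\in L^3$ and $\nabla u\in L^{3/2}\cap L^3$. Hence the stress in (7) satisfies $\int\Sigma:\nabla u=\|\omega\|_2^2$. By (F1), $\|\Sigma\|_2\lesssim\tau^{-1/2}$ and $\|\nabla u\|_{3/2}\lesssim\tau^{-1/3}$. Therefore
$$\|\omega\|_2^2\le\|\Sigma\|_\infty^{1/3}\|\Sigma\|_2^{2/3}\|\nabla u\|_{3/2}\lesssim\tau^{-2/3}\|\Sigma\|_\infty^{1/3}.$$
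With (29), this gives $\|\Sigma\|_\infty\gtrsim\tau^{-1}$.

At each $x$, we have $|\Sigma|=|(L^{-1}H,L(A\sqrt\mu))|\lesssim\|L^{-1}H\|_{L^2_v}$. The spectral theorem gives
$$\|(I-e^{tL/\eta^2})L^{-1}H\|_{L^2_v}\ge(1-e^{-ct/\eta^2})\|L^{-1}H\|_{L^2_v}\gtrsim m|\Sigma|.$$
So the main term of (28) has norm at least $c\eta m/\tau$. For $K_0$ large, the error is at most half of this. Rescaling gives (iv). ∎

**Proof of (v).** Let $t\le1$. By (27), $\partial_tg=O(\eta^{-1})$ in $L^\infty_kW^{3,\infty}$. Differentiating the equation gives
$$\partial_t^2g=\eta^{-2}L\partial_tg+\eta^{-1}\big(2\Gamma(g,\partial_tg)-v\cdot\nabla\partial_tg\big)=O(\eta^{-3})\quad\text{in }L^\infty_{k-1}W^{2,\infty}.$$
The conservation laws read
$$\partial_t\rho[g]=-\eta^{-1}\operatorname{div}u[g],\qquad\partial_tu[g]=-\eta^{-1}\operatorname{div}\,(g,v\otimes v\sqrt\mu).$$
Thus $\partial_t^3u[g]=O(\eta^{-4})$ in $W^{1,\infty}$. At $t=0$ we have $\partial_tu[g]=0$ by parity, and $\partial_tg=\eta^{-1}H$. By (7), $\partial_t^2u[g](0)=\eta^{-2}V$, where
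$$V=\operatorname{div}\Sigma(0)=\Delta u(0)-c_*\omega(0)u(0)^\perp.$$
Taylor's formula gives
$$u[g]=u(0)+\frac{t^2}{2\eta^2}\big(V+O(t/\eta^2)\big)\ \text{ in }W^{1,\infty},\qquad\rho[g]=-\frac{t^3}{6\eta^3}\big(\operatorname{div}V+O(t/\eta^2)\big)\ \text{ in }L^\infty.$$
Since $u(t)=u(0)+\nu t\Delta u(0)+O(t^2)$, we also have
$$u[g]-u=-t\big(\nu\Delta u(0)+O(t/\eta^2)\big).$$

The cut-off equals $1$ for $|x|<3$, and there
$$\Delta u(0)=-\frac{4\alpha}\pi\frac{x^\perp}{(1+|x|^2)^3},\qquad V_{\rm rad}=\frac{c_*\alpha^2}{2\pi^2}\frac{|x|}{(1+|x|^2)^3},\qquad\operatorname{div}V=\frac{c_*\alpha^2}{\pi^2}\frac{1-2|x|^2}{(1+|x|^2)^4}.$$
None of these vanishes on $1\le|x|\le2$, and $u(0)$ is azimuthal and divergence free. So for $t\le c\eta^2$, the four quantities in (v) are comparable to $t$, $t^2/\eta^2$, $t^2/\eta^2$ and $t^3/\eta^3$. Returning to the original variables proves (v) and completes the proof of the theorem. ∎
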